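\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\DD}{\mathbf D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sP}{\mathscr P}
\newcommand{\sW}{\mathscr W}
\newcommand{\sO}{\mathscr O}
\newcommand{\att}{\mathrm{att}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Res}{Res}
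\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\title[Derived categories of moduli spaces on K3 surfaces]{Derived categories of moduli spaces on K3 surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows that wall-crossing does not change the derived category of a moduli space of stable objects on a K3 surface, whatever the characteristic of the ground field.

Let $X$ be a K3 surface and let $\Stab^\dagger(X)$ be Bridgeland's component of its space of stability conditions. Let $v$ be a primitive Mukai vector with $v^2=2n-2>0$. For $\sigma\in\Stab^\dagger(X)$ generic with respect to $v$, the $\sigma$-stable objects of class $v$ have a moduli space $M_\sigma(v)$. It is smooth and projective of dimension $2n$, with trivial canonical bundle. Write $\alpha_\sigma$ for the Brauer class obstructing a universal family. The moduli spaces of Gieseker stable sheaves for general polarizations are among the $M_\sigma(v)$.

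\begin{thm}\label{T:main}
Let $X$ be a K3 surface over an algebraically closed field $k$ of any characteristic, and let $v$ be a primitive Mukai vector with $v^2>0$. For any two $v$-generic $\sigma,\sigma'\in\Stab^\dagger(X)$ and any integer $d$ there is a $k$-linear exact equivalence
$$\D(M_\sigma(v),\alpha_\sigma^d)\simeq\D(M_{\sigma'}(v),\alpha_{\sigma'}^d).$$
In particular, $\D(M_\sigma(v))\simeq\D(M_{\sigma'}(v))$.
\end{thm}

The varieties $M_\sigma(v)$ are birational to one another (see \cite{BM}, and \cite{FL} for positive characteristic), so the last assertion is predicted by the D-equivalence conjecture of Bondal--Orlov and Kawamata \cite{BO,Ka}. In characteristic $0$ the theorem is due to Halpern-Leistner \cite{HL1}. Over $\C$, Maulik, Shen, Yin and Zhang have since proved the conjecture for all varieties of $\mathrm{K3}^{[n]}$-type \cite{MSYZ}.

Neither proof applies in characteristic $p$. The first uses good moduli spaces, slice theorems and the Borel--Weil--Bott theorem, while the automorphism groups of semistable objects are no longer linearly reductive. The second uses twistor lines. Lifting does not settle the matter either, because an equivalence between generic fibers need not extend over the special fiber. Characteristic-free results exist for particular local models \cite{BLV}, but we know of none that covers a general wall. Our argument is global and uses only the representation theory of tori. It places no restriction on $p$, on $n$, or on the height of $X$.

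Theorem \ref{T:main} follows from a more precise statement about a single wall.

\begin{thm}\label{T:window}
Let $\sigma_0\in\Stab^\dagger(X)$ have rational central charge $Z_0$ with $Z_0(v)=-1$, and let $\fM$ be the reduced derived stack of $\sigma_0$-semistable objects of class $v$ and phase $1$. For each integer $d$ there is a full triangulated subcategory $\sW\subset\D(\fM)$ such that restriction gives an equivalence
$$\sW\longrightarrow\D(M_\sigma(v),\alpha_\sigma^d)$$
for every $\sigma$ in a chamber whose closure contains $\sigma_0$.
\end{thm}

We also obtain the following. Over $\C$ and in Picard number one, the example in its last sentence was treated in \cite{ADM}.

\begin{cor}\label{C:hilb}
Suppose there is an isotropic Mukai vector $w$ of positive rank with $\langle v,w\rangle=\pm1$. Then $M_\sigma(v)$ is derived equivalent to the Hilbert scheme $Y^{[n]}$ of a Fourier--Mukai partner $Y$ of $X$. One can take $Y=X$ if $X$ has Picard number $22$ and the characteristic is odd, or if $v=(0,L,\pm1)$.
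\end{cor}

Over $\C$, every smooth projective birational model of $M_\sigma(v)$ with trivial canonical bundle is some $M_{\sigma'}(v)$ \cite{BM}. We do not prove this in characteristic $p$, and we do not treat varieties of $\mathrm{K3}^{[n]}$-type that are not moduli spaces.

\subsection{Outline of the paper}
Section 2 recalls what we need about stacks of semistable objects. In Section 3 we attach a highest weight to a complex at each graded point of a stack. Section 4 studies this number under parabolic restriction and induction.

The category $\sW$ is defined in Section 5 by bounding the highest weights. It is a version of the magic windows of \cite{HLS,HL1} and of the quasi-BPS categories of \cite{PT}. The idea of moving a complex into a window by induced complexes comes from \v Spenko and Van den Bergh \cite{SVdB}. The idea of maximizing a normalized weight comes from Kempf \cite{Ke} and, for stacks, from \cite{HL2}. Our main step is the estimate \eqref{E:cosine}, which lets this procedure run directly on $\fM$.

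Section 6 proves full faithfulness along the Harder--Narasimhan strata, following the pattern of \cite{HL1}. The results above are deduced in Section 7.

\subsection{Notation}
We write $\D(-)$ for the derived category of complexes with bounded coherent cohomology. Functors are derived, and derived schemes are built from simplicial commutative $k$-algebras. For a perfect complex $V=\bigoplus V_j$ of $\Gm$-representations, put
$$\wt V=\sum_j j\,\chi(V_j),\qquad \wt^+V=\sum_{j>0}j\,\chi(V_j).$$
Let $\max V$ and $\min V$ be the largest and smallest weights in its cohomology, with $\max0=-\infty$.

\section{Stacks of semistable objects}

\subsection{Stability}\label{S:facts}
Let $N(X)=\Z\oplus\NS(X)\oplus\Z$ with the Mukai pairing. Until Section 7 we fix $\sigma_0$ as in Theorem \ref{T:window}. Let $\sP$ be the category of $\sigma_0$-semistable objects of phase $1$. Let $m:N(X)\to\Z$ be a positive multiple of $-\mathrm{Re}\,Z_0$; we call it the \emph{mass}.

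We use the following standard facts. Over $\C$ they go back to \cite{Br,To}; for general ground fields see \cite{MYY} and \cite[\S\S11, 21, 25]{BLMNPS}.
\begin{enumerate}
\item[(P1)] The category $\sP$ is abelian of finite length, and $m$ is positive on its nonzero objects. Its objects of mass at most $m(v)$ have only finitely many classes.
\item[(P2)] The objects of $\sP$ of a given class form an open substack of finite type in the stack of complexes \cite{Li}. The morphisms between two families are parametrized by a scheme affine over the base, and the stack has affine diagonal.
\item[(P3)] For a family of objects of $\sP$, the subobjects in $\sP$ of a given class are parametrized by an algebraic space proper over the base.
\item[(P4)] Call a linear map $\theta:N(X)\to\Q$ \emph{generic} if $\theta(v)=0$ and $\theta(K)\ne0$ for all $K\in\sP$ with $0<m(K)<m(v)$. Call $E\in\sP$ of class $v$ \emph{$\theta$-stable} if $\theta(K)<0$ for all subobjects $0\ne K\subsetneq E$ in $\sP$. For each chamber whose closure contains $\sigma_0$ there is a generic $\theta$ such that the stable objects of that chamber are, up to shift, the $\theta$-stable objects.
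\end{enumerate}

\subsection{The derived structure}
The stack in (P2) has a derived enhancement with tangent complex $\RHom(E,E)[1]$ at $E$ \cite{TV}. The determinant maps it to the derived Picard stack of $X$, and the tangent map is the trace \cite[\S3]{STV}. (That computation is written over $\C$ but does not use the characteristic. It is the derived form of $\det(1+x)=1+\operatorname{tr}x$ for a matrix $x$ with entries in a square-zero ideal.)

The \emph{reduced} stack $\fM$ is the preimage of the classical Picard stack, for the class $v$. The trace $\Ext^2(E,E)\to H^2(X,\sO_X)$ is Serre dual to $k\to\Hom(E,E)$, so it is surjective. Hence the cotangent complex $L_\fM|_E$ has cohomology
\begin{equation}\label{E:cotangent}
H^{-1}=\Hom(E,E)/k,\qquad H^0=\Ext^1(E,E)^\vee,\qquad H^1=\Hom(E,E)^\vee .
\end{equation}
Thus $\fM$ is quasi-smooth. Since $\Ext^1(E,E)$ is self-dual, we also have:
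\begin{equation}\label{E:symmetry}
\text{if a torus acts on $E$, the virtual representation $L_\fM|_E$ is self-dual.}
\end{equation}

The scalar automorphisms give a decomposition $\D(\fM)=\bigoplus_d\D(\fM)_d$. For $\theta$ and $\sigma$ related as in (P4), the $\theta$-stable locus $\fM^\theta$ is smooth and classical. It is the $\Gm$-gerbe over $M_\sigma(v)$ of class $\alpha_\sigma$, so $\D(\fM^\theta)_d=\D(M_\sigma(v),\alpha_\sigma^d)$.

\subsection{Gradings and filtrations}
A \emph{graded point} of a stack is a morphism to it from $B\Gm$ over $k$. A graded point $\nu$ of $\fM$ is an object $E=E_1\oplus\dots\oplus E_r$ with $E_i\neq0$ placed in weight $a_i$, where $a_1>\dots>a_r$. Its \emph{type} is $\tau=(u_1,\dots,u_r;a_1,\dots,a_r)$, where $u_i$ is the class of $E_i$. Negating the weights gives $-\nu$ and $-\tau$. The numbers
$$|\nu|^2=\sum a_i^2\,m(u_i),\qquad c(\nu)=\tfrac12\wt^+(\nu^*L_\fM)=\tfrac12\sum_{i<j}(a_i-a_j)\langle u_i,u_j\rangle$$
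depend only on $\tau$, and $c(-\nu)=c(\nu)$. For two commuting gradings $\nu,\mu$ of $E=\bigoplus E_{a,b}$, put $(\nu,\mu)=\sum ab\,m(E_{a,b})$. This pairing is positive definite.

Let $\fG_\tau$ be the derived stack of graded objects of type $\tau$. Let $\fF_\tau$ be the derived stack of filtered objects $0=K_0\subset K_1\subset\dots\subset K_r=E$ with $K_i/K_{i-1}\in\sP$ of class $u_i$. These are open and closed in the derived stacks of maps from $B\Gm$ and from $[\A^1/\Gm]$ to $\fM$, where the coordinate on $\A^1$ has weight $-1$ \cite{HL2,HLP}. There are morphisms
$$\fG_\tau\xleftarrow{\ q\ }\fF_\tau\xrightarrow{\ \pi\ }\fM,$$
and $\pi$ is representable and proper by (P3). At a graded object, the cotangent complexes of $\fF_\tau$ and $\fG_\tau$ are the parts of $L_\fM$ of weight $\le0$ and of weight $0$. At any point, $L_q$ is an iterated extension of the negative weight parts of $L_\fM$ at the associated graded object. So both stacks are quasi-smooth, and so is $q$.

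\subsection{Charts}\label{S:charts}
Let $\fY$ be one of $\fM,\fF_\tau,\fG_\tau$, and let $T$ be a torus. A \emph{chart} at $\nu:BT\to\fY$ consists of an affine derived $T$-scheme $U$, a fixed point $u\in U(k)$, and a morphism $[U/T]\to\fY$ which induces $\nu$ at $u$ and for which $U\to\fY$ is smooth.

Charts exist for the classical truncation of $\fY$. Indeed, by the main theorem of \cite{AHR}, a linearly reductive subgroup $H$ of a smooth stabilizer is realized by a smooth morphism from some $[\Spec A/H]$; we take for $H$ the image of $T$. These charts lift to $\fY$, because the obstructions lie in higher cohomology groups on $[\Spec A/H]$, which vanish. The fiber product of two charts at $\nu$ is again a chart. To \emph{shrink} $U$ is to invert an invariant function not vanishing at $u$.

For a derived algebraic space $U$ with $\Gm$-action, let $U^0$ be the derived fixed locus. Let $U^\att$ be the derived attractor, the space of equivariant maps $\A^1\to U$. Both constructions commute with fiber products. If $U$ is affine, then $\iota:U^\att\to U$ is a closed immersion, and $\sO(U^\att)$ has weights $\le0$, with weight zero part $\sO(U^0)$.

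Suppose $U$ is a chart of $\fM$ at a graded point of type $\tau$. We always shrink it so that all of $U^0$ has type $\tau$. Then $U^0\to\fG_\tau$ and $U^\att\to\fF_\tau$ are smooth, as their relative cotangent complexes are vector bundles.

A finite disjoint union of such charts with $U^0\to\fG_\tau$ surjective will be called an \emph{atlas}. For an atlas, $U^\att\to\fF_\tau$ is also surjective, since a filtered object specializes to its associated graded. If $U_\bullet$ is the \v Cech nerve of $U\to\fM$, then $U_\bullet^0$ and $U_\bullet^\att$ are the \v Cech nerves of these two covers.

\section{Highest weights}

We begin with affine derived schemes.

\begin{lem}\label{L:ideal}
Let $\Spec A'\to\Spec A$ be a $\Gm$-equivariant closed immersion, and let $u$ be a fixed point of $\Spec A'$. If $L_{A'/A}|_u$ has only positive weights, then so does $J\otimes_Ak(u)$, where $J$ is the fiber of $A\to A'$.
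\end{lem}

\begin{proof}
The simplicial algebra $A'\otimes_Ak(u)$ has $\pi_0=k$. It is built from $k$ by attaching homogeneous cells whose weights occur in $L_{A'/A}|_u$. Its augmentation ideal, which is $J\otimes_Ak(u)[1]$, therefore has positive weights.
\end{proof}

\subsection{Presentations}
Let $U=\Spec A$ be quasi-smooth, with a $\Gm$-action and a fixed point $u$. After shrinking, $A$ is a Koszul algebra $\Kos(R;f_1,\dots,f_s)$, where $R$ is smooth and graded and the $f_i$ are homogeneous. Then $L_U|_u=[\fe\to\ft]$, where $\ft$ is the cotangent space of $\Spec R$ and $\fe$ is spanned by the equations. We can choose the presentation \emph{minimal}, meaning that $\fe\to\ft$ is zero. Write $R^0$ for the ring of the fixed locus of $\Spec R$.

For equivariant $F\in\D(U)$, the complex $F(u)=F\otimes_Rk(u)$ is perfect. Put
$$h_U(F)=\max F(u)-\wt^+\ft,\qquad \beta_u(F)=2^{-s}\dim H^*(F(u)).$$
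The number $\beta_u(F)$ does not involve the grading, and it is independent of the presentation. Indeed, $F(u)$ is the Koszul complex of $F$ on generators of the maximal ideal, and a redundant generator doubles its total dimension and raises $s$ by one. Moreover $\beta_u$ is additive on direct sums, and it vanishes only if $F$ is zero near $u$.

Let $\Gamma(F)$ be the local cohomology of $F$ along $U^\att$, and let $\Gamma^\tp(F)$ be its part of weight $h_U(F)$.

\begin{lem}\label{L:local}
Suppose $F(u)\ne0$. After shrinking $U$, the following hold.
\begin{enumerate}
\item The weights of $\Gamma(F)$ are at most $h_U(F)$, and up to shift
$$\Gamma^\tp(F)\simeq(F\otimes_RR^0)_{\max F(u)}\otimes\det(\ft_{>0})^{-1}.$$
In particular $h_U(F)$ is independent of the presentation.
\item The map $\iota^!F\to\Gamma(F)$ is an isomorphism in weights $\ge h_U(F)$. Hence $\Gamma^\tp(F)$ is an object of $\D(U^0)$.
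\item If $f:(U',u')\to(U,u)$ is equivariant and quasi-smooth, then
$$h_{U'}(f^*F)=h_U(F)-\wt^+(L_f|_{u'}),\qquad\beta_{u'}(\Gamma^\tp(f^*F))=\beta_u(\Gamma^\tp(F)).$$
\end{enumerate}
\end{lem}

\begin{proof}
After shrinking, $F$ is represented over $R$ by a finite complex of graded free modules whose generators have the weights of $F(u)$. The ideal $I\subset R$ generated by elements of positive weight is generated by a regular sequence lifting a basis of $\ft_{>0}$. The ring $R/I$ has weights $\le0$ and weight zero part $R^0$. So the local cohomology of $R$ along $I$ has weights at most $-\wt^+\ft$, and in that weight it is a shift of $R^0\otimes\det(\ft_{>0})^{-1}$. Tensoring with $F$ proves (1).

The immersion $\iota$ satisfies the hypothesis of Lemma \ref{L:ideal} at every fixed point. Locally, then, its ideal $J$ has a graded free resolution with generators of positive weight. It follows that $\RHom_A(J,\Gamma(F))$ has weights less than $h_U(F)$. Now (2) follows from the triangle
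$$\iota^!F\to\Gamma(F)\to\RHom_A(J,\Gamma(F)).$$

For (3), present $U'$ by adjoining homogeneous variables $\ft'$ and equations $\fe'$ to the presentation of $U$. Then $L_f|_{u'}=[\fe'\to\ft']$ and
$$(f^*F)(u')=F(u)\otimes{\textstyle\bigoplus_j(\bigwedge^j\fe')[j]}.$$
The highest weight of the exterior algebra is $\wt^+\fe'$, which gives the first formula. That weight occurs with multiplicity $2^{\dim\fe'_0}$. By (1), $\beta_u(\Gamma^\tp(F))$ is $2^{-\dim\fe_0}$ times the dimension of the highest weight part of $H^*(F(u))$. This gives the second formula.
\end{proof}

\begin{defn}
Let $\nu$ be a graded point of $\fY$, let $U$ be a chart at $\nu$, and let $F\in\D(\fY)$. The \emph{highest weight} of $F$ at $\nu$ and its \emph{multiplicity} are
$$h(F,\nu)=h_U(F_U)+\wt^+(\Omega_{U/\fY}|_u),\qquad n(F,\nu)=\beta_u(\Gamma^\tp(F_U)).$$
They are $-\infty$ and $0$ if $F$ vanishes near the point.
\end{defn}

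By Lemma \ref{L:local}(3), applied to the fiber product of two charts, these numbers do not depend on $U$. For the trivial grading, $n$ defines $\beta$ on $\fY$. In a distinguished triangle, the highest weight of each term is at most the maximum of those of the other two.

\begin{lem}\label{L:rules}
\begin{enumerate}
\item For $B\in\D(\fG_\tau)$ and a graded point $\tilde\mu$ of $\fF_\tau$,
$$h(q^*B,\tilde\mu)=h(B,q\tilde\mu)-\wt^+(\tilde\mu^*L_q),\qquad n(q^*B,\tilde\mu)=n(B,q\tilde\mu).$$
\item The duality $\DD=\mathscr Hom(-,\sO_\fM)$ of $\D(\fM)$ satisfies $h(\DD F,-\nu)=h(F,\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U'$ be a chart at $\tilde\mu$ and $U$ a chart at $q\tilde\mu$. Applying Lemma \ref{L:local}(3) to $U'\times_{\fG_\tau}U\to U$ proves (1).

For (2), self-duality of the Koszul complex gives $(\DD F)(u)=F(u)^\vee\otimes\det\fe[s]$. Therefore
$$h(\DD F,-\nu)-h(F,\nu)=\wt\ft-\wt\fe-\wt\Omega_{U/\fM}|_u=\wt\nu^*L_\fM,$$
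which is zero by \eqref{E:symmetry}.
\end{proof}

\section{Restriction and induction}

Fix a type $\tau$ and an integer $w$. Let $\D_{\le w}\subset\D(\fM)$ be the subcategory of complexes $F$ with $h(F,\nu)\le w$ for all $\nu$ of type $\tau$. We also regard such a $\nu$ as a point of $\fG_\tau$.

\begin{prop}\label{P:res}
There is an exact functor $\Res_w:\D_{\le w}\to\D(\fG_\tau)$ and a natural map $q^*\Res_wF\to\pi^!F$ with the following properties.
\begin{enumerate}
\item For each chart $U$ at a point of type $\tau$, both sides have weights $\le w$ on $U^\att$, and the map is an isomorphism in weight $w$.
\item The complex $\Res_wF$ is nonzero at $\nu$ if and only if $h(F,\nu)=w$. In that case, near $u$ and up to shift,
$$\Res_wF|_{U^0}\simeq\Gamma^\tp(F_U)\otimes\det(\Omega_{U/\fM})_{>0}.$$
\end{enumerate}
\end{prop}

\begin{proof}
The map $U^\att\to U\times_\fM\fF_\tau$ is a closed immersion of spaces smooth over $\fF_\tau$. Its conormal bundle restricts on $U^0$ to $(\Omega_{U/\fM})_{>0}$. So, up to shift, $\pi^!F|_{U^\att}$ is $\iota^!F_U$ tensored with the determinant of that bundle. By Lemma \ref{L:local}, applied at each point of $U^0$, it has weights $\le w$, and its weight $w$ part is as described in (2).

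For modules with weights $\le w$ over rings with weights $\le0$, taking the weight $w$ part commutes with base change. Given an atlas, the weight $w$ parts of $\pi^!F|_{U_\bullet^\att}$ therefore form a descent datum on $U_\bullet^0$. It defines $\Res_wF$, and multiplication by $\sO(U_\bullet^\att)$ defines the map.
\end{proof}

\begin{lem}\label{L:perturb}
Let $F\in\D_{\le w}$, and let $\nu$ be of type $\tau$ with $h(F,\nu)=w$. Let $\mu$ be a grading commuting with $\nu$, viewed as a graded point of $\fG_\tau$. Then for $N\gg0$,
$$h(F,N\nu+\mu)=Nw+h(\Res_wF,\mu).$$
\end{lem}

\begin{proof}
Choose a $\Gm^2$-chart $U$ of $\fM$ at $(\nu,\mu)$ and a bigraded presentation. The $\nu$-fixed locus is a chart of $\fG_\tau$ at $\mu$. Let $\gamma$ run over the weights of the virtual representation $\ft-\Omega_{U/\fM}|_u$, counted with signs. Let $b$ be the largest $\mu$-weight in the part of $F(u)$ of largest $\nu$-weight. Write $x^+=\max(x,0)$.

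The isomorphisms in Lemma \ref{L:local}(1) and Proposition \ref{P:res}(2) are $\mu$-equivariant, so
$$h(\Res_wF,\mu)=b-\sum_{\gamma(\nu)>0}\gamma(\mu)-\sum_{\gamma(\nu)=0}\gamma(\mu)^+.$$
For $N\gg0$, the definition of $h(F,N\nu+\mu)$ gives $N\,h(F,\nu)$ plus the same expression.
\end{proof}

To control $\pi_*$ we need a Bia{\l}ynicki-Birula filtration. Let $U$ be a chart of $\fM$ at a graded point of a second type $\tau'$, with weights $b_1>\dots>b_l$. Put $\Phi=U\times_\fM\fF_\tau$, and let $Y\subset\Phi$ be the preimage of $U^\att$.

A fixed point of $\Phi$ gives an object with a grading $\mu$ of type $\tau'$ and a filtration of type $\tau$ by graded subobjects. The associated graded object carries commuting gradings $\nu$ and $\mu$. Let $\Phi^0_t\subset\Phi^0$ be the open and closed locus where $(\nu,\mu)=t$.

\begin{lem}\label{L:BB}
There is a finite decreasing filtration of $Y$ by closed invariant subsets $Y_{\ge t}$ such that the attractor of $\Phi_t^0$ maps by a closed immersion into $\Phi\setminus Y_{\ge t+1}$, with image $Y_{\ge t}\setminus Y_{\ge t+1}$.
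\end{lem}

\begin{proof}
A point of $Y$ gives an object with two filtrations: $K_\bullet$ of type $\tau$, and $K'_\bullet$ of type $\tau'$ coming from $U^\att$. Its limit is the associated graded of $K'_\bullet$, with the filtration induced by $K_\bullet$. Summation by parts shows that the value of $(\nu,\mu)$ at the limit is
$$g=\text{constant}+\sum_{i<r,\ j<l}(a_i-a_{i+1})(b_j-b_{j+1})\,m(K_i\cap K'_j).$$
Each function $m(K_i\cap K_j')$ is upper semicontinuous. Indeed, by (P1)--(P3), the existence of a common subobject of $K_i$ and $K'_j$ of at least a given mass is a closed condition. So the sets $Y_{\ge t}=\{g\ge t\}$ are closed.

Since $\Phi$ is separated, the attractor of $\Phi_t^0$ maps to $\Phi$ by a monomorphism. Its image is $\{g=t\}$. It remains to check the valuative criterion of properness over $\Phi\setminus Y_{\geq t+1}$.

Consider a discrete valuation ring mapping into $\{g=t\}$. The coefficients in $g$ are positive, so no $m(K_i\cap K'_j)$ jumps. By (P3), the generic intersection extends to a family of subobjects, contained in $K_i$ and $K_j'$. Its special fiber has the same mass as the special intersection, and so equals it. Thus the intersections form families compatible with base change. The Rees construction for $K'_\bullet$ then gives the required equivariant map from $\A^1$ to $\Phi$ over the valuation ring.
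\end{proof}

A graded object $\nu$ of type $\tau$ has the filtration $K_i=E_1\oplus\dots\oplus E_i$. This gives a graded point $\tilde\nu$ of $\fF_\tau$, which we call \emph{tautological}.

\begin{prop}\label{P:push}
Let $G\in\D(\fF_\tau)$ and $w'\in\Z$. Suppose that $h(G,\tilde\mu)\le w'$ for all graded points $\tilde\mu$ of $\fF_\tau$ such that $\pi\tilde\mu$ has type $\tau'$.
\begin{enumerate}
\item We have $h(\pi_*G,\mu)\le w'$ for all $\mu$ of type $\tau'$.
\item Suppose that $\tau'=\tau$, and that $h(G,\tilde\mu)<w'$ whenever such a $\tilde\mu$ is not tautological. Then $\beta_\nu(\Res_{w'}\pi_*G)$ equals $n(G,\tilde\nu)$ if $h(G,\tilde\nu)=w'$, and is zero otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Keep the preceding notation and put $w''=w'-\wt^+\Omega_{U/\fM}|_u$. We may assume that the weights of $\Omega_{U/\fM}$ are constant on $U^0$. By base change, $\Gamma((\pi_*G)_U)$ is the cohomology of $G_\Phi$ with supports in $Y$. By Lemma \ref{L:BB}, this is an iterated extension of the cohomologies with supports in the attractors of the $\Phi_t^0$.

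Cover $\Phi_t^0$ by an equivariant \'etale map $V\to\Phi\setminus Y_{\ge t+1}$, with $V$ affine and $V^0$ mapping to $\Phi^0_t$ \cite{AHR}. Then $V^\att=\Phi^\att\times_{\Phi^0}V^0$ \cite{Dr,Ri}. By \'etale descent, the term indexed by $t$ is the totalization of $\Gamma(G_{V_\bullet})$, where $V_\bullet$ is the \v Cech nerve of $V\to\Phi$. At each fixed point, $V_j$ is a chart of $\fF_\tau$, with relative cotangent bundle pulled back from $\Omega_{U/\fM}$. So all these complexes have weights $\le w''$, by Lemma \ref{L:local}. This proves (1).

In (2), the Cauchy--Schwarz inequality shows that the tautological fixed points are exactly those with $t=|\tau|^2$. The other terms vanish in weight $w''$. For $t=|\tau|^2$, the map $\Phi_t^0\to U^0$ is bijective and has a section. It is also \'etale, because $L_\pi$ has no weight zero part at a tautological point. Hence it is an isomorphism. The weight $w''$ part of $\Gamma((\pi_*G)_U)$ is therefore the coherent complex on the affine scheme $U^0$ glued from the weight $w''$ parts of $\Gamma(G_V)$. Taking $\beta$ proves (2).
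\end{proof}

\section{Moving a complex into the window}

Fix a linear map $\delta:N(X)\to\Q$ with $\delta(v)=d$. For $\nu$ of type $\tau$, write $\delta(\nu)=\delta(\tau)=\sum a_i\delta(u_i)$.

\begin{defn}
The \emph{excess} of $F\in\D(\fM)$ at $\nu$ is
$$\epsilon(F,\nu)=h(F,\nu)+c(\nu)-\delta(\nu).$$
The \emph{window} $\sW_\delta\subset\D(\fM)_d$ is the full triangulated subcategory of complexes with $\epsilon(F,\nu)\le0$ for all $\nu$.
\end{defn}

\begin{thm}\label{T:surjective}
Let $\theta$ be generic. For each $F\in\D(\fM)_d$ there is an $F'\in\sW_\delta$ with $F'|_{\fM^\theta}\simeq F|_{\fM^\theta}$.
\end{thm}

Two preliminary results are needed. Put
$$e(F)=\sup_{\nu\ne0}\ \epsilon(F,\nu)/|\nu|.$$
The ratio is unchanged when $\nu$ is replaced by a positive multiple. Call a type \emph{extremal} for $F$ if its weights have no common divisor and the supremum is attained at a point of that type. If $F\in\D(\fM)_d$ and $\nu$ has a single weight, then $\epsilon(F,\nu)$ is $0$ or $-\infty$. So extremal types have $r\ge2$ when $e(F)>0$.

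\begin{lem}\label{L:discrete}
There is a positive integer $N_0$, independent of $F$, with the following property. If $e(F)>0$, then $e(F)^2\in N_0^{-1}\Z$, and the set of extremal types is finite and nonempty.
\end{lem}

\begin{proof}
By (P1) there are finitely many ordered decompositions $v=u_1+\dots+u_r$ to consider. Fix one, and let $T=\Gm^r$ act on an object $E=\bigoplus E_i$ with these classes. Choose a $T$-chart and a minimal presentation. By \eqref{E:cotangent}, the weights of the virtual representation $\ft-\Omega_{U/\fM}|_u$ have the form $a\mapsto a_i-a_j$.

It follows that on the closed cone $a_1\ge\dots\ge a_r$ the excess is a maximum of linear forms in $a$, one for each $T$-weight of $F(u)$. Their coefficients lie in $N_1^{-1}\Z$, where $N_1$ is twice a common denominator of $\delta$. At nearby $T$-fixed points only a subset of the same forms occurs. By quasi-compactness, $e(F)$ is thus the largest of finitely many numbers $\sup\ell(a)/|a|$, each taken over such a cone.

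When one of these is positive, strict convexity of the norm shows that it is attained on a unique ray. Consider the face containing this ray in its relative interior. In the coordinates of that face, $\ell=\sum\ell_jb_j$ and $|b|^2=\sum m_jb_j^2$, with $\ell_j\in N_1^{-1}\Z$ and integers $1\le m_j\le m(v)$. The ray is spanned by the rational vector $(\ell_j/m_j)$, and the square of the maximum is $\sum\ell_j^2/m_j$. So we can take $N_0=N_1^2\,m(v)!$.
\end{proof}

\begin{prop}\label{P:step}
Suppose $e=e(F)>0$, and let $\tau$ be extremal for $F$. There is a complex $B\in\D(\fG_\tau)$ and a map $\pi_*q^*B\to F$ whose cone $F'$ has $e(F')\le e$. If $e(F')=e$, then every extremal type of $F'$ is an extremal type of $F$ different from $\tau$.
\end{prop}

\begin{proof}
Let $w$ be the largest value of $h(F,\nu)$ for $\nu$ of type $\tau$, so that
$$w+c(\tau)-\delta(\tau)=e|\tau|.$$
Take $B=\Res_wF$ and the map adjoint to $q^*B\to\pi^!F$.

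Let $\tilde\mu$ be a graded point of $\fF_\tau$. Its associated graded object carries commuting gradings $\nu$ and $\mu$, where $\nu$ has type $\tau$ and $\mu$ has the type of $\pi\tilde\mu$. We claim that
\begin{equation}\label{E:cosine}
h(q^*B,\tilde\mu)+c(\mu)-\delta(\mu)\ \le\ e\,\frac{(\nu,\mu)}{|\nu|}.
\end{equation}
We may assume that $B$ is nonzero at $\nu$. Let $\gamma$ run over the weights of $L_\fM$ at the bigraded object, counted with signs. Write $P_+,P_0,P_-$ for the sums of $\gamma(\mu)^+$ over the $\gamma$ with $\gamma(\nu)$ positive, zero and negative, respectively. Then
$$c(\mu)=\tfrac12(P_++P_0+P_-),\qquad h(q^*B,\tilde\mu)=h(B,\mu)-P_-,$$
the latter by Lemma \ref{L:rules}(1). So the left side of \eqref{E:cosine} is
$$Q=h(B,\mu)+\tfrac12(P_++P_0-P_-)-\delta(\mu).$$

By \eqref{E:symmetry} we have $\sum_{\gamma(\nu)>0}\gamma(\mu)=P_+-P_-$. Hence for $N\gg0$,
$$c(N\nu+\mu)=Nc(\nu)+\tfrac12(P_+-P_-+P_0).$$
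Together with Lemma \ref{L:perturb} and the definition of $e$, this gives
$$Ne|\nu|+Q=\epsilon(F,N\nu+\mu)\le e\,|N\nu+\mu|.$$
Letting $N\to\infty$ proves \eqref{E:cosine}.

For $\mu\ne0$, the right side of \eqref{E:cosine} is less than $e|\mu|$ unless $\mu$ is a positive multiple of $\nu$. By Proposition \ref{P:push}(1),
$$\epsilon(\pi_*q^*B,\mu)<e|\mu|$$
whenever $\mu\neq0$ has a type that is not a positive multiple of $\tau$. For the same reason $\pi_*q^*B\in\D_{\le w}$, and Proposition \ref{P:push}(2) applies with $w'=w$.

The complex $B$ has pure weight $w$, and $L_q$ has only negative weights at a tautological point. So Proposition \ref{P:push}(2) and Lemma \ref{L:rules}(1) give
$$\beta_\nu(\Res_w\pi_*q^*B)=\beta_\nu(B)$$
for every $\nu$ of type $\tau$. On the other hand, taking weight $w$ parts in
$$q^*B\to\pi^!\pi_*q^*B\to\pi^!F$$
shows that $\Res_w\pi_*q^*B\to\Res_wF=B$ is a split surjection. The complementary summand has $\beta=0$ everywhere, so it vanishes.

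Therefore $\Res_wF'=0$. This means that $h(F',\nu)<w$ for all $\nu$ of type $\tau$. At types not proportional to $\tau$, the excess of $F'$ is at most the larger of the excesses of $F$ and $\pi_*q^*B$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surjective}]
If $e(F)\le0$ there is nothing to prove. Otherwise let $\tau$ be extremal. Since $r\geq2$ and $\theta$ is generic, $\theta(u_1)\ne0$.

If $\theta(u_1)>0$, the image of $\fF_\tau$ misses $\fM^\theta$. The complex $F'$ of Proposition \ref{P:step} then agrees with $F$ on $\fM^\theta$.

If $\theta(u_1)<0$, then $\theta(u_2+\dots+u_r)>0$, so the image of $\fF_{-\tau}$ misses $\fM^\theta$. By Lemma \ref{L:rules}(2), the excess of $\DD F$ at $-\nu$, computed with $-\delta$, equals $\epsilon(F,\nu)$. We apply Proposition \ref{P:step} to $\DD F$, $-\delta$ and $-\tau$, and dualize the result.

In either case we pass to the summand in $\D(\fM)_d$. We obtain a complex with the same restriction to $\fM^\theta$. It has either a smaller value of $e$, or the same value and fewer extremal types. By Lemma \ref{L:discrete}, finitely many such steps lead to $e\le0$.
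\end{proof}

\section{Full faithfulness}

Call $\delta$ \emph{general} if $\delta(\tau)\notin\frac12\Z$ for every type $\tau$ occurring in $\fM$ with $a_i=r-i$ and $\sum a_iu_i\notin\Q v$. There are finitely many such types, so general $\delta$ with $\delta(v)=d$ exist.

\begin{thm}\label{T:faithful}
If $\delta$ is general and $\theta$ is generic, then restriction $\sW_\delta\to\D(\fM^\theta)_d$ is fully faithful.
\end{thm}

\subsection{The strata}
Objects of $\sP$ have Harder--Narasimhan filtrations for the slope $\theta/m$. We give the factors the weights $a_i=r-i$. The complement of $\fM^\theta$ consists of the objects with $r\ge2$. For these, $\theta(\sum a_iu_i)=\sum_{j<r}\theta(K_j)>0$, so $\delta(\tau)\notin\frac12\Z$.

We remove these objects one type at a time, in order of decreasing area of the Harder--Narasimhan polygon. Let $\fU$ be the open substack that remains at some stage, and let $\tau$ be the next type. By maximality of the area, a filtration of type $\tau$ on an object of $\fU$ is its Harder--Narasimhan filtration. Hence
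$$\fS:=\pi^{-1}(\fU)=q^{-1}(\fG_\tau^{\mathrm{ss}}),$$
where $\fG_\tau^{\mathrm{ss}}$ is the open locus on which all the factors are semistable.

At a point $\nu$ of $\fG_\tau^{\mathrm{ss}}$ we have $\Hom(E_i,E_j)=0$ for $i<j$. This has two consequences. First, the proper injective map $\pi:\fS\to\fU$ is unramified, so it is a closed immersion. Second, by \eqref{E:cotangent},
\begin{equation}\label{E:HN}
H^{-1}(\nu^*L_\fM)\text{ has no negative weights.}
\end{equation}
Let $J$ be the fiber of $\sO_\fU\to\pi_*\sO_\fS$.

\begin{lem}\label{L:vanish}
For $F,G\in\sW_\delta$ and $j\ge0$ we have
$$\RHom_\fU(F\otimes J^{\otimes j}\otimes\pi_*\sO_\fS,\,G)=0.$$
\end{lem}

\begin{proof}
Put $\kappa=\delta(\tau)-c(\tau)$, which is not an integer. By adjunction, the complex in question is $\RHom_\fS(P,\pi^!G)$, where $P=\pi^*(F\otimes J^{\otimes j})$.

We first show that $\nu^*P$ has weights $>\kappa$ for each point $\nu$ of $\fG_\tau^{\mathrm{ss}}$. Choose a chart $U=\Spec A$ at $\nu$ with a minimal presentation. By \eqref{E:HN}, $\fe$ has no negative weights. Computing $\wt^+$ for the grading $-\nu$, we therefore have
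$$\wt^+\ft-\wt^+\Omega_{U/\fM}|_u=2c(\tau).$$
So $h(F,-\nu)=-\min F(u)-2c(\tau)$, where $\min$ refers to $\nu$. The inequality $\epsilon(F,-\nu)\le0$ now says that $\min F(u)\ge\kappa$, and hence $\min F(u)>\kappa$.

We have $\nu^*F=F(u)\otimes_{A(u)}k$, and the exterior algebra $A(u)$ on $\fe$ has weights $\ge0$. The bar resolution shows that $\nu^*F$ has weights $>\kappa$. Finally, $\nu^*J$ has positive weights by Lemma \ref{L:ideal}, since $L_\pi$ does. This proves the assertion about $P$.

Choose an atlas $U\to\fU$ for $\fG_\tau^{\mathrm{ss}}$, as in \ref{S:charts}. It suffices to show that the graded $\RHom(P,\pi^!G)$ vanishes in weight zero on each $U_i^\att$. By Proposition \ref{P:res}, $\pi^!G$ has weights $<\kappa$ there. It is complete for its filtration by weights, and the graded pieces are modules on $U_i^0$. The restriction of $P$ to $U_i^0$ has weights $>\kappa$, by the assertion above and Nakayama's lemma. So $P$ has no graded maps to any shift of these pieces.
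\end{proof}

\begin{proof}[Proof of Theorem \ref{T:faithful}]
Let $F,G\in\sW_\delta$, and let $H=\mathscr Hom(F,G)|_\fU$, which is bounded below. It suffices to show that the cohomology of $H$ does not change when $\fS$ is removed from $\fU$.

The cone of $J^{\otimes(j+1)}\to J^{\otimes j}$ is $J^{\otimes j}\otimes\pi_*\sO_\fS$. So Lemma \ref{L:vanish} gives
$$\mathrm R\Gamma(\fU,H)=C(H),\qquad\text{where }C(-)=\varinjlim_j\RHom(J^{\otimes j},-).$$
Let $i$ be the inclusion of $\fU\setminus\fS$. Since $i^*J=\sO$, we have $C(i_*i^*H)=\mathrm R\Gamma(\fU\setminus\fS,H)$. It remains to see that $C$ kills bounded below quasi-coherent complexes supported on $\fS$.

Each $J^{\otimes j}$ is connective with coherent cohomology. Truncation and filtered colimits therefore reduce us to coherent sheaves supported on $\fS$, and extensions reduce us to sheaves of the form $\pi_*H'$. For these, the transition maps in the colimit are zero, because $\pi^*J\to\sO_\fS$ is zero.
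\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:window}]
Take $\sW=\sW_\delta$ for a general $\delta$. Given a chamber, choose $\theta$ as in (P4). By Theorem \ref{T:faithful}, restriction identifies $\sW$ with a full triangulated subcategory of $\D(\fM^\theta)_d$. Every coherent sheaf of weight $d$ on $\fM^\theta$ extends to one on $\fM$, so by Theorem \ref{T:surjective} it lies in this subcategory. These sheaves generate $\D(\fM^\theta)_d$ as a triangulated category.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The action of $\C$ on stability conditions does not change the moduli spaces. We use it to normalize central charges by $Z(v)=-1$. The walls for $v$ are locally finite \cite[\S9]{Br}, and with this normalization they lie in rational hyperplanes $\mathrm{Im}\,Z(u)=0$.

Since $\Stab^\dagger(X)$ is connected, any two chambers are joined by a finite chain in which consecutive chambers share a face of codimension one. Each such face contains a point $\sigma_0$ with rational central charge. Applying Theorem \ref{T:window} at these points and composing the equivalences proves the theorem.
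\end{proof}

\begin{proof}[Proof of Corollary \ref{C:hilb}]
For a general polarization, the moduli space $Y$ of stable sheaves of class $w$ is a K3 surface. Since $\langle v,w\rangle=\pm1$, it has a universal family. This gives an equivalence $\Psi:\D(X)\to\D(Y)$ taking these sheaves to skyscraper sheaves. These facts are due to Mukai; see \cite[\S3]{LO} for positive characteristic.

By Theorem \ref{T:main} we may take $\sigma$ near the large volume limit, so that these sheaves are $\sigma$-stable of the same phase \cite[\S14]{Br}. All skyscraper sheaves on $Y$ are then $\Psi\sigma$-stable of the same phase, so $\Psi\sigma\in\Stab^\dagger(Y)$ \cite[\S\S10--11]{Br}.

The vector $\Psi v$ has rank $\pm1$ and square $2n-2$. Up to a shift, its moduli space in a Gieseker chamber is therefore $Y^{[n]}$. Theorem \ref{T:main}, applied on $Y$, gives
$$\D(M_\sigma(v))=\D(M_{\Psi\sigma}(\Psi v))\simeq\D(Y^{[n]}).$$

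In odd characteristic, a K3 surface of Picard number $22$ has no Fourier--Mukai partner other than itself \cite[Theorem 1.1]{LO}. If $v=(0,L,\pm1)$, we can take $w=(1,0,0)$. Then $Y$ parametrizes the ideal sheaves of points, so $Y=X$.
\end{proof}

\end{document}
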